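\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\M}{\mathsf M}
\newcommand{\Vin}{V_{\rm in}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
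\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{\bf Shock formation from generic small periodic data\\ for the isentropic compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that shock formation is generic for small solutions of the isentropic Euler equations on almost every flat two-dimensional torus. For an open and dense set of smooth profiles $\Vin$ and all small $\eps$, the solution with datum $\eps\Vin$ forms a shock at time $T_*/\eps+O(1)$, where $T_*$ is explicit. The data have no symmetry and no dominant direction, and the vorticity may be as large as the sound waves. Up to the blowup time the solution has size $O(\eps)$, its gradient blows up at the rate $1/(T-t)$, and its vorticity follows the incompressible Euler equations. The first singularity is a $C^{1/3}$ cusp. The same holds in higher dimensions if the incompressible flow is smooth up to time $T_*$. In particular, the lifespan of periodic flows with ill-prepared data tends to a finite limit as the Mach number tends to zero.
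\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T=\R^d/\Lambda$ be a flat torus, $d\ge2$. We study the isentropic Euler equations
\begin{equation}\label{euler}
\p_t\rho+\dv(\rho u)=0,\qquad \p_t(\rho u)+\dv(\rho u\otimes u)+\nabla\big(\rho^\gamma/\gamma\big)=0,\qquad\gamma>1,
\end{equation}
near the gas at rest with unit density. With $\alpha=\frac{\gamma-1}2$, we write the sound speed as $\rho^\alpha=1+\alpha\sigma$, use the unknown $U=(\sigma,u)$, and prescribe
\begin{equation}\label{data}
U(0,\cdot)=\eps\Vin,\qquad \Vin\in C^\infty(\T;\R^{1+d}),\qquad 0<\eps\ll1 .
\end{equation}

In one space dimension, Lax \cite{Lax} showed that small nonconstant periodic data always break down, after a time of order $1/\eps$. In several dimensions, shock formation is known for data in which one wave dominates, and for small data on $\R^d$, where the waves separate as they travel. A general periodic datum fits neither description. It consists of infinitely many sound waves and a vortical flow, all of the same order in $\eps$, and these cross one another about $1/\eps$ times before any of them breaks. To our knowledge it has been an open question whether such data form shocks. We show that typically they do.

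\begin{theorem}[\bf Rough statement of the main theorem]
Let $\gamma>1$. On almost every flat two-dimensional torus there is an open and dense set of profiles $\Vin\in C^\infty$ for which the following holds. For all small $\eps$, the solution of \eqref{euler}--\eqref{data} forms a shock at a time $T_\eps=T_*/\eps+O(1)$, with $T_*$ given explicitly by $\Vin$. On $[0,T_\eps)$ the solution and its vorticity are $O(\eps)$, while $\|\nabla U(t)\|_{L^\infty}$ is comparable to $1/(T_\eps-t)$. At time $T_\eps$ the solution has a cusp of regularity exactly $C^{1/3}$.
\end{theorem}

Theorem~\ref{thm:main} is the precise statement, in all dimensions $d\ge2$. It has two restrictions. The arithmetic condition on the lattice excludes the square torus, and the condition on the profile excludes data for which two sound waves break at the same leading-order time. Both are discussed in Section~\ref{sec:concl}.

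\subsection{Earlier work on shock formation}

For the one-dimensional theory see \cite{Lax,KM,Majda}. Sideris \cite{Sideris} proved breakdown for classes of data on $\R^3$ by an argument that needs a region of undisturbed gas ahead of the wave. Alinhac \cite{Alinhac99} described the first singularity of small solutions of quasilinear wave equations by unfolding it with an eikonal function. Christodoulou \cite{Chr} and Christodoulou--Miao \cite{CM} developed a geometric theory of shock formation for irrotational fluids. Klainerman--Wang--Yang--Yu \cite{KWYY} have recently addressed the inevitability of shocks for small perturbations on $\R^3$.

Vorticity was first treated by Luk--Speck \cite{LS18,LS21}, for perturbations of simple plane waves. Buckmaster--Shkoller--Vicol \cite{BSV}, whose paper is the starting point of this one, constructed two-dimensional shocks with $O(1)$ vorticity in an azimuthal symmetry class, and identified the blowup time, the location and the $C^{1/3}$ profile. They removed the symmetry in \cite{BSV2,BSV3}. Abbrescia--Speck \cite{AS22,AS26} and Shkoller--Vicol \cite{SV} followed such solutions up to portions of the boundary of their maximal development. In all of these works with vorticity, one steepening wave is built into the data, and the other waves are weaker than it or less steep.

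General small periodic data have been studied by averaging, in weakly nonlinear geometric optics \cite{HMR,JMR} and in the low Mach number limit \cite{Schochet,Gallagher,Masmoudi,Danchin}. The averaged system consists of the incompressible Euler equations together with equations of Burgers type for the sound waves. This theory shows that the solution exists at least as long as the averaged system stays smooth. It gives no upper bound for the lifespan, because the error estimates degenerate as the averaged solution steepens.

\subsection{Shock formation among interacting waves}

The solutions considered here differ from earlier ones in three ways.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The steepening wave is not put in by hand. Every lattice direction carries a sound wave, and the evolution selects one of them.
\item The other waves do not disperse, and they are not small relative to the one that breaks. They displace its front by $O(\eps)$, which is eventually much more than the width of the steep layer.
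\item The vorticity evolves nonlinearly while the shock forms. In the low Mach number scaling of Corollary~\ref{cor:mach}, velocity, vorticity and blowup time are all of order one.
\end{enumerate}

\section{Outline of the proof}

\subsection{Averaging in an unfolded coordinate}

For $\xi\in\R^d$ put
\[
J(\xi)=\begin{pmatrix}0&\xi^T\\ \xi&0\end{pmatrix},\qquad A(U,\xi)=(u\cdot\xi)\,{\rm Id}+(1+\alpha\sigma)J(\xi),\qquad r(\xi)=\Big(1,\frac{\xi}{|\xi|}\Big).
\]
For smooth solutions, \eqref{euler} is the symmetric hyperbolic system $\p_tU+A(U,\nabla)U=0$, that is,
\begin{equation}\label{sym}
\p_tU+J(\nabla)U+Q(U,U)=0,\qquad Q(U,U')=(u\cdot\nabla)U'+\alpha\sigma J(\nabla)U' .
\end{equation}
To leading order, $U/\eps$ solves the linear acoustic equations in $t$ and is modulated in the slow time $\tau=\eps t$. One of its plane waves, with wave vector $n$, breaks first, at $\tau=T_*$. The terms of the usual two-scale expansion become more and more singular as $\tau\to T_*$.

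We therefore expand in a coordinate $\zeta$ that labels the fronts of this wave, and we expand the position $h$ of the fronts together with $U$. The main step, Proposition~\ref{prop:formal}, is that every term of this expansion is smooth on the \emph{closed} interval $0\le\tau\le T_*$. The linear problems to be solved reduce to ordinary differential equations in $\zeta$ in which the degenerate Jacobian $\mu=\p_\zeta h$ appears only as a multiplier. The arithmetic condition on the torus ensures that no product of the other waves is stationary along the rays while varying along the front.

\subsection{From the expansion to the shock}

The expansion gives an approximate solution with error $O(\eps^\infty)$, meaning $O(\eps^k)$ for every $k$. Its gradient blows up like $1/(t_*-t)$ at a time $t_*=T_*/\eps+O(1)$. Gr\"onwall's inequality then loses only a power of $\eps$ up to time $t_*-\eps^3$, so the true solution follows the approximate one that far.

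On the remaining short interval we estimate the true solution in its own unfolded coordinates. At order $N$ we allow the energy to blow up like a power of $\min\mu$ that does not depend on $N$. Integration in time then bounds the lower derivatives. This step uses Alinhac's unfolding \cite{Alinhac99} and good unknown \cite{Alinhac89}, and a simple form of Christodoulou's descent scheme \cite{Chr}.

\subsection{Paper outline}

Section~\ref{sec:av} derives the averaged system. Section~\ref{sec:main} states and proves the main theorem. Section~\ref{sec:concl} lists open cases, and Appendix~\ref{sec:app} contains the arithmetic. Constants $c,C,s$ may change from line to line and never depend on $\eps$.

\section{The averaged system}\label{sec:av}

Let $\Lambda^*=\{k:\ k\cdot\Lambda\subset2\pi\Z\}$, let $b_1,\dots,b_d$ be a basis of $\Lambda^*$, and let $g_{ij}=b_i\cdot b_j$.

\begin{definition}\label{def:dio}
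The torus $\T$ is \emph{Diophantine} if for every $D$ there are $c,s>0$ such that $|P(g)|\ge c\|P\|^{-s}$ for every nonzero polynomial $P$ of degree at most $D$ in the entries $g_{ij}$, $i\le j$, with integer coefficients. Here $\|P\|$ is the largest modulus of a coefficient.
\end{definition}

This does not depend on the basis, and it holds for almost every $g$ (Lemma~\ref{lem:ae}). From now on $\T$ is Diophantine.

A \emph{free wave} is a smooth solution $Z$ of $\p_tZ+J(\nabla)Z=0$ on $\R\times\T$. Any smooth function on $\T$ is the initial value of a unique free wave. By Fourier expansion,
\begin{equation}\label{free}
Z=(\bar\sigma,v(x))+\sum_{\nu}a_\nu(\nu\cdot x-|\nu|t)\,r(\nu),\qquad
a_\nu(\theta)=\frac12\sum_{j\ne0}r(\nu)\cdot\widehat Z(0,j\nu)\,e^{ij\theta}.
\end{equation}
The sum runs over the primitive vectors $\nu$ of $\Lambda^*$, with $\nu$ and $-\nu$ counted separately. The number $\bar\sigma$ is constant, $\dv v=0$, and $\|a_\nu\|_{C^s}=O(|\nu|^{-s})$ for every $s$. We write $\bar Z=(\bar\sigma,\bar v)$ for the mean of $Z$.

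For a series $f=\sum f_{\omega,k}e^{i(k\cdot x-\omega t)}$, let $\cP f$ be the free wave obtained by projecting each $f_{\omega,k}$ orthogonally onto $\ker(J(k)-\omega)$. Then $\cP(\p_t+J(\nabla))=0$. For a family $Z(\tau)$ of free waves, set
\[
\cS(Z)=\p_\tau Z+\cP Q(Z,Z).
\]
The next computation is classical; compare \cite{Masmoudi,Danchin}.

\begin{lemma}\label{lem:av}
In the decomposition \eqref{free}, the components of $\cS(Z)$ are
\begin{equation}\label{avsys}
\p_\tau\bar\sigma,\qquad \p_\tau v+\mathbb P(v\cdot\nabla v),\qquad
\p_\tau a_\nu+\big(\bar v\cdot\nu+\alpha\bar\sigma|\nu|+(1+\alpha)|\nu|a_\nu\big)\p_\theta a_\nu,
\end{equation}
where $\mathbb P$ is the Leray projection.
\end{lemma}

\begin{proof}
Write $Z=(\sigma,v+\nabla\phi)$, and consider first the time frequency $\omega=0$. The velocity component of $Q(Z,Z)$ is the sum of $v\cdot\nabla v$, a gradient, and terms linear in $\phi$, which have time average zero. The spatial mean of the first component is $(\alpha-1)$ times that of $\sigma\dv u=-\sigma\p_t\sigma$, which also has time average zero. This gives the first two expressions.

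Now let $\omega=\pm|k|\neq0$. Two nonzero null vectors $(\omega_1,k_1)$ and $(\omega_2,k_2)$ have a null sum only if they are parallel. So two sound waves contribute only if they have the same $\nu$, and they give $(1+\alpha)|\nu|a_\nu\p_\theta a_\nu$. The mean $\bar Z$ gives the constant part of the speed. Finally, a sound mode $k_1$ and a mode $k_2\ne0$ of $v$ contribute only if $|k_1+k_2|=|k_1|$. By Lemma~\ref{lem:arith}(a) this forces $k_2=-2k_1$, so $\hat v(k_2)\perp k_1$. The interaction is then a multiple of $(0,\hat v(k_2))$, which is orthogonal to $r(\pm k_1)$.
\end{proof}

Thus $\cS(Z)=0$ consists of the incompressible Euler equations for $v$ and one Burgers equation for each $\nu$. If $a_\nu^{\rm in}$ and $v_{\rm in}$ are the components of the free wave with initial value $\Vin$, then $a_\nu$ breaks at the slow time
\begin{equation}\label{Tstar}
T_\nu=\frac1{(1+\alpha)\,|\nu|\,\max(-\p_\theta a_\nu^{\rm in})}\in(0,\infty],\qquad\text{and we set}\qquad T_*=\min_\nu T_\nu .
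\end{equation}
The minimum exists since $T_\nu\to\infty$ as $|\nu|\to\infty$. It is finite unless $\Vin$ consists of a constant $\sigma$ and a divergence-free velocity.

\section{Formation of shocks}\label{sec:main}

\subsection{Assumptions on the initial datum}

\begin{itemize}
\item[(H1)] $T_*<\infty$, and $T_\nu=T_*$ for exactly one primitive vector, denoted by $n$.
\item[(H2)] The solution $v$ of the incompressible Euler equations with datum $v_{\rm in}$ is smooth on $[0,T_*]$.
\item[(H3)] $\p_\theta a_n^{\rm in}$ attains its minimum at a single point $\zeta_*$, and $\p_\theta^3a_n^{\rm in}(\zeta_*)>0$.
\end{itemize}
Assumption (H2) holds automatically if $d=2$ or if the datum is irrotational. Assumption (H3) is used only to describe the cusp. We put
\[
r=r(n),\qquad \ell=(\alpha|n|,n),\qquad \Gamma=\ell\cdot r=(1+\alpha)|n| .
\]

\subsection{Statement of the main result}

\begin{theorem}[\bf Shock formation for periodic data]\label{thm:main}
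Let $d\ge2$, $\gamma>1$, let $\T$ be Diophantine, and let $\Vin\in C^\infty$ satisfy {\rm(H1)} and {\rm(H2)}. There are $\eps_0,c,C>0$ such that for $0<\eps<\eps_0$ the smooth solution of \eqref{euler}--\eqref{data} has a finite lifespan $T_\eps$, with the following properties.

\underline{Blowup time.} $|T_\eps-T_*/\eps|\le C$.

\underline{Bounded amplitude and blowup rate.} For $0\le t<T_\eps$,
\begin{equation}\label{rate}
\|U(t)\|_{L^\infty}\le C\eps,\qquad \frac c{T_\eps-t}\le\|\nabla U(t)\|_{L^\infty}\le\frac C{T_\eps-t}.
\end{equation}

\underline{Vorticity.} For $0\le t<T_\eps$,
\begin{equation}\label{vort}
\|\curl u(t)-\eps\curl v(\eps t)\|_{L^\infty}\le C\eps^2 .
\end{equation}

\underline{Profile and location.} If {\rm(H3)} also holds, then $\|U(t)\|_{C^{1/3}}\le C\eps$ on $[0,T_\eps)$, and $U(t)$ converges uniformly as $t\to T_\eps$. The limit is not in $C^\beta$ for any $\beta>1/3$. It is $C^1$ outside a set on which
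\begin{equation}\label{loc}
n\cdot x-|n|T_\eps=\zeta_*+T_*\big(\ell\cdot\overline{\Vin}+\Gamma a_n^{\rm in}(\zeta_*)\big)+O(\eps)\pmod{2\pi}.
\end{equation}

\underline{Stability.} There is an integer $N_0$ such that all of this remains true for every smooth datum with $\|U(0)-\eps\Vin\|_{H^{N_0}}\le\eps^{N_0}$.
\end{theorem}

\begin{corollary}[\bf Genericity]
If $d=2$, the conclusions of Theorem~\ref{thm:main} hold for all $\Vin$ in a subset of $C^\infty$ that is dense, and open in the $C^3$ topology.
\end{corollary}

\begin{proof}
Up to a constant, $a^{\rm in}_\nu(\theta)$ is the average of $\frac12r(\nu)\cdot\Vin$ over $\{\nu\cdot x=\theta\}$. Hence $|\nu|^j\|\p_\theta^ja^{\rm in}_\nu\|_{L^\infty}\le C\|\Vin\|_{C^j}$ for $j\ge1$. It follows that $1/T_\nu$ is continuous in $\Vin\in C^1$, and that $1/T_\nu\le C|\nu|^{-1}\|\Vin\|_{C^2}$. So (H1) and (H3) together are open in $C^3$. For density, first add a small sound wave if there is none. Then multiply $a^{\rm in}_n$ by $1+\eta$ for one minimizing $n$, with $\eta>0$ small, and perturb it slightly so that (H3) holds.
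\end{proof}

\begin{corollary}[\bf Low Mach number limit]\label{cor:mach}
Let $\Vin=(\sigma_{\rm in},u_{\rm in})$ satisfy {\rm(H1)} and {\rm(H2)} on a Diophantine torus. The solution of
\[
\p_t\rho+\dv(\rho u)=0,\quad \p_tu+u\cdot\nabla u+\eps^{-2}\rho^{\gamma-2}\nabla\rho=0,\qquad (\rho^\alpha,u)|_{t=0}=(1+\eps\alpha\sigma_{\rm in},u_{\rm in}),
\]
forms a shock at time $T_*+O(\eps)$. Up to that time, $\curl u=\curl v+O(\eps)$ uniformly.
\end{corollary}

This is Theorem~\ref{thm:main} after the rescaling $(\rho,u)\mapsto(\rho,u/\eps)(t/\eps,x)$. The rest of this section proves the theorem.

\subsection{Unfolded coordinates}

Choose the basis of $\Lambda^*$ with $b_1=n$, and use on $\T$ the moving coordinates
\[
\theta=n\cdot x-|n|t,\qquad y_j=b_j\cdot x\quad(2\le j\le d),
\]
taken modulo $2\pi$. Then $\nabla=n\,\p_\theta+\nabla_y$, where $\nabla_y=\sum_{j\ge2}b_j\p_{y_j}$. We introduce a label $\zeta$ by $\theta=h(t,\zeta,y)$, with $h-\zeta$ periodic, and keep the letter $U$ for the solution as a function of $(t,\zeta,y)$. Put
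\[
\mu=\p_\zeta h,\qquad \xi=n-\nabla_yh,\qquad \cT=\p_t+A(U,\nabla_y),\qquad \lambda(U,\xi)=u\cdot\xi+(1+\alpha\sigma)|\xi|-|n| .
\]
Where $\mu>0$, the physical gradient is $\nabla_y+\mu^{-1}\xi\,\p_\zeta$, and $\mu$ times the left side of \eqref{sym} equals
\begin{equation}\label{E}
\cE(U,h):=\mu\,\cT U+\big(A(U,\xi)-|n|-\p_th\big)\p_\zeta U .
\end{equation}
We shall impose the eikonal equation
\begin{equation}\label{eik}
\p_th=\lambda(U,\xi).
\end{equation}
The matrix in \eqref{E} then becomes
\begin{equation}\label{M}
\M=(1+\alpha\sigma)\big(J(\xi)-|\xi|\big).
\end{equation}
It is symmetric, its kernel is spanned by $r(\xi)$, and it is negative definite on $r(\xi)^\perp$. Differentiating \eqref{eik} in $\zeta$ gives
\begin{equation}\label{mu}
(\p_t+\p_\xi\lambda\cdot\nabla_y)\mu=\p_U\lambda\cdot\p_\zeta U,\qquad \p_U\lambda=(\alpha|\xi|,\xi).
\end{equation}
Let $\M_0=J(n)-|n|$, and let $\Pi$ be the orthogonal projection onto $r^\perp$.

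\subsection{A formal solution that is smooth up to the breaking time}

\paragraph{Function spaces and divisors.}
Let $\Omega_p$ be the set of numbers $\omega=\pm|k_1|\pm\dots\pm|k_p|$ with $k_i\in\Lambda^*$. Let $H_p(\omega)$ be the least value of $1+\sum|k_i|$ over such representations. Let $\Lambda'$ be the lattice spanned by $b_2,\dots,b_d$, so that $k'\cdot x$ is a function of $y$ for $k'\in\Lambda'$. We denote by $\cA$ the class of series
\[
f=\sum_{\omega\in\Omega_p,\ k'\in\Lambda'}f_{\omega,k'}(\tau,\zeta)\,e^{i(k'\cdot x-\omega t)},\qquad\text{for some }p\ge2,
\]
whose coefficients are smooth on $[0,T_*]\times\R/2\pi\Z$ and satisfy
\[
\|f_{\omega,k'}\|_{C^s}\le C_sH^{-s}\quad\text{for all }s,\qquad H:=H_p(\omega)+|k'| .
\]
The number of indices with $H\le R$ is polynomial in $R$. So these series converge with all derivatives, uniformly in $t\in\R$. The class $\cA$ is an algebra. It is stable under differentiation, and under multiplication of the coefficients by numbers that grow polynomially in $H$. We write $\av f=f_{0,0}$ for the average in $(t,y)$.

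In the coordinates $(t,\theta,y)$, the operator $\p_t+J(\nabla)$ acts on $e^{i(\kappa\theta+k'\cdot x-\omega t)}$ as $i$ times the matrix
\begin{equation}\label{symbol}
K+\kappa\M_0=J(\kappa n+k')-(\omega+\kappa|n|),\qquad K:=J(k')-\omega .
\end{equation}
Put $\delta=\frac12r\cdot Kr=n\cdot k'/|n|-\omega$.

\begin{lemma}\label{lem:div}
For each $p$ there are $c,C,s$ such that the following holds for $(\omega,k')\in\Omega_p\times\Lambda'\setminus\{(0,0)\}$. We have $|\delta|\ge cH^{-s}$. If the matrix \eqref{symbol} is singular for a real $\kappa$, then $|\kappa|\le CH^s$, and either $\kappa\in\Z$ or $\dist(\kappa,\Z)\ge cH^{-s}$.
\end{lemma}

\begin{proof}
If $\delta=0$, Lemma~\ref{lem:arith}(b) gives $k'\in\Z n$, hence $k'=0$ and $\omega=0$. So $\delta\ne0$, and Lemma~\ref{lem:arith}(c) applies to $|n|\delta$. The matrix is singular exactly when $\omega+\kappa|n|=0$ or $(\omega+\kappa|n|)^2=|\kappa n+k'|^2$, that is, when
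\[
|n|\,\kappa=-\omega\qquad\text{or}\qquad 2|n|\delta\,\kappa=\omega^2-|k'|^2 .
\]
This bounds $|\kappa|$. If $l$ is the nearest integer to $\kappa$, apply Lemma~\ref{lem:arith}(c) to $\omega+l|n|$ or to $\omega^2-|k'|^2-2l|n|\delta$.
\end{proof}

\paragraph{The two-scale system.}
We look for $U=\eps V$ and $h$ as functions of $(\tau,t,\zeta,y)$, and replace $\p_t$ by $\p_t+\eps\p_\tau$, also inside $\cT$. For $X=(V,h)$ define $\cF=(\cF^h,\cF^r,\cF^\perp)$ by
\begin{equation}\label{F}
\cF^h=(\p_t+\eps\p_\tau)h-\lambda(\eps V,\xi),\qquad \cF^r=r(\xi)\cdot\cT V,\qquad \cF^\perp=\Pi\big(\mu\cT V+\M\,\p_\zeta V\big),
\end{equation}
with $\M$ as in \eqref{M}. No division by $\mu$ occurs here. The vector $\mathcal G=\mu\cT V+\M\p_\zeta V$ satisfies
\begin{equation}\label{G}
\Pi\mathcal G=\cF^\perp,\qquad r(\xi)\cdot\mathcal G=\mu\cF^r,\qquad \eps^{-1}\cE(\eps V,h)=\mathcal G-\cF^h\,\p_\zeta V .
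\end{equation}
For $\xi$ near $n$, the first two relations determine $\mathcal G$. So $\cF=0$ implies $\cE=0$ and \eqref{eik}.

\paragraph{The leading term.}
Every free wave can be written uniquely as $a^\flat(\theta)r+W$, where $W$ has no component $a_n$ and its mean $\bar W$ is orthogonal to $r$. We call $a^\flat$ the \emph{main part} and $W$ the \emph{transversal part}. The modes of $W$ are the constants orthogonal to $r$ and the free modes with $(\omega,k')\ne(0,0)$. In particular $\av W=\bar W$.

Let $Y=(h_0,a,W)$, where $h_0-\zeta$ and $a$ are smooth periodic functions of $(\tau,\zeta)$ and $W(\tau)$ is a smooth family of transversal free waves. Write $\mu_0=\p_\zeta h_0$, and let $W\circ h_0$ denote $W$ evaluated at $\theta=h_0(\tau,\zeta)$. Then $W\circ h_0\in\cA$. Since $\M_0r=0$,
\begin{equation}\label{XY}
X[Y]:=\big(a\,r+W\circ h_0,\ h_0\big)\qquad\text{solves}\qquad \cF|_{\eps=0}=0\quad\text{for every }Y .
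\end{equation}
Where $\mu_0>0$, it represents the free wave $Z[Y]=a^\flat r+W$ with $a^\flat\circ h_0=a$. By Lemma~\ref{lem:av}, the main part of $\cS(Z[Y])$, composed with $h_0$, is
\begin{equation}\label{mainpart}
\p_\tau a-\frac{\p_\zeta a}{\mu_0}\Big(\p_\tau h_0-\ell\cdot(ar+\bar W)\Big).
\end{equation}

We now fix $Y$ so that $Z=Z[Y]$ solves $\cS(Z)=0$ with initial value $\Vin$. Namely, $a(\zeta)=a_n^{\rm in}(\zeta)+\frac12r\cdot\overline{\Vin}$,
\begin{equation}\label{h0}
h_0=\zeta+\tau\big(\ell\cdot\overline{\Vin}+\Gamma a_n^{\rm in}(\zeta)\big),\qquad \mu_0=1+\tau\Gamma a'(\zeta),\qquad \min_\zeta\mu_0=1-\tau/T_*,
\end{equation}
and $W$ is obtained from \eqref{avsys}. By (H1) and (H2), $W$ is smooth on $[0,T_*]$. Indeed $T_*/T_\nu\le1-c$ for all $\nu\ne n$, so the method of characteristics preserves the rapid decay of the $a_\nu$. We write $V_0=ar+W\circ h_0$.

If $X$ is a formal power series in $\eps$ with leading term $X[Y]$ and further coefficients in $\cA$, then $\xi=n+O(\eps)$, and $\cF(X)$ is a formal power series with coefficients in $\cA$. For $\tau<T_*$ we can invert $\theta=h$ formally. This defines the \emph{physical profile} $V^\flat(\tau,t,\theta,y)$ by $V^\flat\circ h=V$. Its coefficients belong to $\cA$ on compact subintervals of $[0,T_*)$.

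\begin{proposition}\label{prop:formal}
There is a formal series $X=X[Y]+\sum_{j\ge1}\eps^jX_j$, with all $X_j\in\cA$, such that $\cF(X)=0$ on $[0,T_*]$ and $V^\flat=\Vin$ at $\tau=t=0$.
\end{proposition}

\begin{proof}
Let $j\ge1$, and suppose that $X$ is a polynomial in $\eps$ of the stated form such that
\[
\cF(X)=\eps^jG+O(\eps^{j+1}),\qquad G=(G^h,G^r,G^\perp)\in\cA,
\]
and that the initial condition holds modulo $\eps^{\max(j-1,1)}$. This is true for $j=1$ with $X=X[Y]$. We change $X$ at orders $\max(j-1,1)$ and $j$ so that the same statement holds for $j+1$. Each coefficient is changed at most twice, so this proves the proposition.

\smallskip\noindent{\bf Step 1. The obstructions.}
For $\tau<T_*$ we have
\begin{equation}\label{phys}
(\p_t+\eps\p_\tau)V^\flat+J(\nabla)V^\flat+\eps Q(V^\flat,V^\flat)=\eps^jG^\flat+O(\eps^{j+1}),
\end{equation}
where $\p_t$ is taken at fixed $x$. By \eqref{G} and $|r|^2=2$,
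\begin{equation}\label{Gflat}
\mu_0\,G^\flat\circ h_0=G^\perp+\tfrac12\mu_0G^r\,r-G^h\p_\zeta V_0 .
\end{equation}
Define
\[
f_h=\av{G^h},\qquad f_a=\tfrac12\big\langle G^r-G^h\,r\cdot(\p_\theta W)\circ h_0\big\rangle,\qquad f_W=\text{the transversal part of }\cP G^\flat .
\]
By \eqref{Gflat}, the main part of $\cP G^\flat$, composed with $h_0$, is
\begin{equation}\label{mainG}
f_a-\frac{\p_\zeta a}{\mu_0}f_h .
\end{equation}
So for $\tau<T_*$ the triple $f=(f_h,f_a,f_W)$ carries the same information as $(\av{G^h},\cP G^\flat)$.

We claim that $f$ is smooth on $[0,T_*]$. This is clear for $f_h$ and $f_a$. The Fourier coefficients of $f_W$ are projections of
\begin{equation}\label{coef}
\frac1{2\pi}\int_0^{2\pi}e^{-i\kappa h_0}\big(\mu_0\,G^\flat\circ h_0\big)_{\omega,k'}\,d\zeta,\qquad\kappa\in\Z,
\end{equation}
onto the kernel of \eqref{symbol}. The right side of \eqref{Gflat} belongs to $\cA$, and $|\kappa|\le CH^s$ for the modes of $f_W$ by Lemma~\ref{lem:div}. Hence these coefficients and their $\tau$-derivatives are smooth up to $T_*$ and decay rapidly in $|\kappa|+|k'|$. This proves the claim.

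A change of $X$ at order $\eps^j$ changes $G^\flat$ by an element of the range of $\p_t+J(\nabla)$, and changes $G^h$ by derivatives in $t$ and $y$. It therefore leaves $f$ unchanged for $\tau<T_*$, and by continuity for $\tau=T_*$.

\smallskip\noindent{\bf Step 2. Removing the obstructions.}
If $j=1$, then $\cP G^\flat=\cS(Z)=0$ and $\av{G^h}=\p_\tau h_0-\ell\cdot(ar+\bar W)=0$, so $f=0$.

Let $j\ge2$. For a variation $\dot Y=(\dot h,\dot a,\dot W)$ of $Y$, let $\dot X\in\cA$ and $\dot Z$ be the corresponding first variations of $X[Y]$ and $Z[Y]$. Replace $X$ by $X+\eps^{j-1}\dot X$. By \eqref{XY} the residual is still $O(\eps^j)$. The physical profile changes by $\eps^{j-1}\dot Z+O(\eps^j)$. By \eqref{phys}, $\cP G^\flat$ changes by the linearization $\cS'(Z)\dot Z$. Since $\nabla_y\dot h=0$, the average $\av{G^h}$ changes by $\p_\tau\dot h-\ell\cdot(\dot ar+\av{\dot W})$. Now linearize \eqref{mainpart}, in which $\p_\tau a$ and the bracket both vanish at $Y$, and compare with \eqref{mainG}. We find that the new $f$ is zero if
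\begin{equation}\label{slow}
\p_\tau\dot a=-f_a,\qquad \p_\tau\dot h=\ell\cdot(\dot ar+\av{\dot W})-f_h,\qquad\big(\cS'(Z)\dot Z\big)_{\rm transversal}=-f_W .
\end{equation}

This system is triangular. The mean of the last equation gives $\av{\dot W}$ by integration in $\tau$. The first two equations then give $\dot a$ and $\dot h$. The mean of $\dot Z$ is now known; it equals
\[
\av{\dot W}+\frac r{2\pi}\int_0^{2\pi}(\mu_0\dot a-\dot h\,\p_\zeta a)\,d\zeta,
\]
which is smooth on $[0,T_*]$. By Lemma~\ref{lem:av}, the remaining equations involve the main wave only through this mean. They are the linearized incompressible Euler equations about $v$ and the linearized Burgers equations about the $a_\nu$, $\nu\ne n$. Their coefficients and sources are smooth on $[0,T_*]$, and the $a_\nu$ and the Burgers sources decay rapidly in $\nu$. So \eqref{slow} has a smooth solution on $[0,T_*]$ for any smooth initial value.

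We take $\dot h(0)=0$. Since free waves have arbitrary initial values, we can choose $\dot a(0)$ and $\dot W(0)$ so that $\dot Z$ cancels the coefficient of $\eps^{j-1}$ in $V^\flat$ at $\tau=t=0$. The initial condition now holds modulo $\eps^j$.

\smallskip\noindent{\bf Step 3. The correction at order $j$.}
We may now assume $f=0$. Adding $\eps^j\tilde h$ to $h$ changes $G^h$ by $(\p_t+|n|^{-1}n\cdot\nabla_y)\tilde h$, and this operator has symbol $i\delta$. Since $\av{G^h}=0$, Lemma~\ref{lem:div} provides $\tilde h\in\cA$ which makes $G^h=0$. This changes $G^r$ and $G^\perp$ within $\cA$ and keeps $f=0$.

Adding $\eps^j\tilde V$ to $V$ does not affect $G^h$. It removes $G^r$ and $G^\perp$ if, for each $(\omega,k')$, the corresponding coefficients satisfy
\begin{equation}\label{fast}
i\,r\cdot K\tilde V=-G^r,\qquad \Pi\big(i\mu_0K\tilde V+\M_0\p_\zeta\tilde V\big)=-G^\perp .
\end{equation}
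For $(\omega,k')=(0,0)$ we have $K=0$. Also $\av{G^r}=2f_a=0$, and $\int\av{G^\perp}\,d\zeta=0$ because $f_W$ has mean zero. Since $\M_0$ is invertible on $r^\perp$, \eqref{fast} is solved by integration.

For $(\omega,k')\neq(0,0)$ write $\tilde V=qr+P$ with $P\perp r$. The first equation gives
\[
q=\frac{iG^r-r\cdot KP}{2\delta},
\]
and the second becomes
\[
\M_0\p_\zeta P+i\mu_0\tilde KP=-G^\perp+\frac{\mu_0G^r}{2\delta}\,\Pi Kr,\qquad \tilde KP:=\Pi KP-\frac{r\cdot KP}{2\delta}\,\Pi Kr .
\]
On $r^\perp$, the matrix $\tilde K$ is symmetric and $-\M_0$ is positive definite. So $r^\perp$ has a basis of vectors $e$, orthonormal for $-\M_0$, such that $(\tilde K+\kappa\M_0)e=0$ with $\kappa=\kappa(e)$ real. These vectors do not depend on $(\tau,\zeta)$. The vector $\tilde e=e-\frac{r\cdot Ke}{2\delta}r$ lies in the kernel of \eqref{symbol}. Writing $P=\sum p_ee$, we obtain the scalar equations
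\begin{equation}\label{ode}
\p_\zeta p_e-i\kappa\mu_0\,p_e=g_e,\qquad g_e=\big(G^\perp+\tfrac12\mu_0G^rr\big)\cdot\tilde e .
\end{equation}
If $\kappa\notin\Z$, a periodic solution is
\[
p_e(\zeta)=\frac1{1-e^{2\pi i\kappa}}\int_{\zeta-2\pi}^\zeta e^{i\kappa(h_0(\zeta)-h_0(\zeta'))}g_e(\zeta')\,d\zeta' .
\]
If $\kappa\in\Z$, then $\int_0^{2\pi}e^{-i\kappa h_0}g_e\,d\zeta=0$, by \eqref{Gflat}, \eqref{coef} and $f_W=0$. In this case
\[
p_e(\zeta)=\int_0^\zeta e^{i\kappa(h_0(\zeta)-h_0(\zeta'))}g_e(\zeta')\,d\zeta'
\]
is periodic. Both formulas are smooth on the closed interval $[0,T_*]$. By Lemma~\ref{lem:div}, all their derivatives lose only powers of $H$. Hence $\tilde V\in\cA$, and we take its real part. The residual is now $O(\eps^{j+1})$.
\end{proof}

\subsection{The solution up to shortly before the shock}

We extend $a$ and $h_0$ past $\tau=T_*$ by their explicit formulas. We extend $W$ and the $X_j$ smoothly in $\tau$ by Seeley's extension operator \cite{Seeley}. We then sum the series by Borel's method and set $\tau=\eps t$. The Taylor coefficients of $\cF$ in $\eps$ are smooth and vanish for $\tau\le T_*$, so they are $O(\eps^\infty)$ for $\tau\le T_*+\eps^{1/2}$. We obtain a pair $(U^a,h^a)$ on $0\le t\le T_*/\eps+\eps^{-1/2}$ such that, with all derivatives in $(t,\zeta,y)$,
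\begin{gather}
U^a=\eps V_0+O(\eps^2),\qquad h^a=h_0+O(\eps),\label{app1}\\
\p_th^a-\lambda(U^a,\xi^a)=O(\eps^\infty),\qquad\cE(U^a,h^a)=O(\eps^\infty).\label{app2}
\end{gather}
Here $V_0$ and $h_0$ are evaluated at $\tau=\eps t$. By \eqref{h0}, the first time $t_*$ at which $\mu^a=\p_\zeta h^a$ has a zero satisfies
\begin{equation}\label{tstar}
t_*=T_*/\eps+O(1).
\end{equation}

\begin{lemma}\label{lem:min}
Let $(U,h)$ be defined on a subinterval of $[0,t_*+1]$, with $\mu\ge0$. Suppose that it satisfies \eqref{app1} in $C^2$, and \eqref{eik} up to an error $O(\eps^2)$ in $C^1$. Let $m(t)=\min_{\zeta,y}\mu$. There are $c_0,C_0>0$ such that, for small $\eps$,
\begin{equation}\label{steep}
\Gamma a'(\zeta)\le-\frac1{2T_*}\quad\text{and}\quad\p_U\lambda\cdot\p_\zeta U\le-c_0\eps\qquad\text{wherever }\mu\le c_0 .
\end{equation}
Moreover $|m'|\le C_0\eps$, and $m'(t)\le-\frac12c_0\eps$ for almost every $t$ with $m(t)\le c_0$.
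\end{lemma}

\begin{proof}
We have $\mu=1+\eps t\,\Gamma a'+O(\eps)$ and $\eps t\le T_*+O(\eps)$, which gives the first inequality. The second follows, for small $c_0$, from
\[
\p_U\lambda\cdot\p_\zeta U=\eps\Gamma a'+\eps\mu_0\,\ell\cdot(\p_\theta W)\circ h_0+O(\eps^2).
\]
The function $m$ is Lipschitz, and for almost every $t$ its derivative equals $\p_t\mu$ at a minimum point. There $\nabla_y\mu=0$, so \eqref{mu} gives the last two claims.
\end{proof}

For the approximate solution, the lemma gives
\begin{equation}\label{ma}
c\,\eps(t_*-t)\le m^a(t)\le C\eps(t_*-t),\qquad 0\le t\le t_* .
\end{equation}
Set $t_1=t_*-\eps^3$. On $[0,t_1]$ we have $m^a\ge c\eps^4$. Let $\widehat U(t,x)$ be the function $U^a$ expressed in physical coordinates through $\theta=h^a$.

\begin{proposition}\label{prop:long}
The solution $U$ of \eqref{sym} and \eqref{data} exists on $[0,t_1]$. On this interval $U-\widehat U=O(\eps^\infty)$, with all derivatives in $(t,x)$.
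\end{proposition}

\begin{proof}
Passing to physical derivatives costs only powers of $m^a$. So $\widehat U$ satisfies \eqref{sym} and \eqref{data} up to errors $O(\eps^\infty)$ in every $H^k$, and $|\nabla^j\widehat U|\le C_j\eps(m^a)^{1-2j}$ for $j\ge1$. With $\varrho=\eps^8$, \eqref{ma} gives
\[
\varrho^{j-1}\|\nabla^j\widehat U(t)\|_{L^\infty}\le\frac{C_j}{t_*-t},\qquad j\ge1 .
\]
The difference $R=U-\widehat U$ satisfies
\[
\p_tR+J(\nabla)R+Q(\widehat U+R,R)+Q(R,\widehat U)=O(\eps^\infty).
\]
Fix $k>d/2+1$ and put $\|R\|_*^2=\sum_{|I|\le k}\varrho^{2|I|}\|\p_x^IR\|_{L^2}^2$. We use the energy estimate for symmetric systems, with the Leibniz rule for the terms containing $\widehat U$ and the Moser commutator estimate for $Q(R,R)$. Each factor $\nabla^j\widehat U$ comes with the weight $\varrho^{j-1}$, so
\[
\frac d{dt}\|R\|_*\le C_k\Big(\frac1{t_*-t}+\|\nabla R\|_{L^\infty}\Big)\|R\|_*+O(\eps^\infty).
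\]
As long as $\|\nabla R\|_{L^\infty}\le\eps$, the bracket has integral $O(\log\frac1\eps)$ over $[0,t_1]$. Hence $\|R\|_{H^k}=O(\eps^\infty)$, which improves the assumption on $\nabla R$. The solution therefore continues to $t_1$. Time derivatives are estimated from the equation.
\end{proof}

\subsection{Bootstrap assumptions}

For $t\ge t_1$, let $h$ be the solution of \eqref{eik} with $h(t_1)=h^a(t_1)$, where $U$ is the true solution evaluated at $\theta=h$. This is a Hamilton--Jacobi equation in $(t,y)$ with parameter $\zeta$. Its solution stays smooth as long as $U$ is smooth and $h$ is bounded in $C^2$. Because $\p_\zeta U=\mu\,\p_\theta U$, \eqref{mu} shows that $\mu$ stays positive.

From now on $U$ is expressed in these coordinates, so $\cE(U,h)=0$. The symbol $\p$ denotes any derivative in $(t,\zeta,y)$. By Proposition~\ref{prop:long}, \eqref{app2} and $m^a(t_1)\ge c\eps^4$,
\begin{equation}\label{init}
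\p^I(U-U^a,\,h-h^a)=O(\eps^\infty)\quad\text{at }t=t_1,\quad\text{for every }I .
\end{equation}

Let $N$ be a large integer, chosen below, and let $k_0=\lfloor N/2\rfloor+2$. Let $[t_1,T)$ be the largest interval, with $T\le t_1+\eps^2$, on which $U$ and $h$ are smooth and
\begin{equation}\label{boot}
|\p^I(U-U^a,\,h-h^a)|\le\eps^2\qquad\text{for }|I|\le k_0 .
\end{equation}
In what follows, $C_N$ may depend on $N$, while $c$ and $C$ do not. The parameter $\eps$ is small depending on $N$.

By \eqref{app1} and \eqref{boot}, on $[t_1,T)$,
\begin{equation}\label{low}
|U|+|\p U|+|\p^2U|+|\p\xi|+|\p\M|+|\p_t\mu|+|\nabla_y\mu|\le C\eps,\qquad |\p^I(U,h-\zeta)|\le C_N\quad(|I|\le k_0).
\end{equation}
Lemma~\ref{lem:min} applies, and $m_1:=m(t_1)$ is comparable to $\eps^4$. Hence
\begin{equation}\label{window}
c\eps\le-m'\le C\eps,\qquad m\le C\eps^4,\qquad T-t_1\le C\eps^3 .
\end{equation}
Since $\mu$ is positive and periodic with bounded second derivatives,
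\begin{equation}\label{glaeser}
|\p_\zeta\mu|+|\nabla_y\mu|\le C\sqrt\mu .
\end{equation}
Let $\Pi_\xi$ be the orthogonal projection onto $r(\xi)^\perp$. The equation $\mu\cT U+\M\p_\zeta U=0$ gives
\begin{equation}\label{struct}
r(\xi)\cdot\cT U=0,\qquad|\Pi_\xi\p_\zeta U|\le C\eps\mu .
\end{equation}

\subsection{Closure of the bootstrap}

For $|I|=N$ define the good unknown
\[
\Psi_I=\p^IU-\frac{\p^Ih}\mu\,\p_\zeta U .
\]
Let $w(\zeta)=C_2-2T_*\Gamma a(\zeta)$, with the constant $C_2$ chosen so that $w\ge1$. By \eqref{steep}, $w'\ge1$ where $\mu\le c_0$. Hence
\begin{equation}\label{w}
w'\ge1-C\mu\quad\text{everywhere}.
\end{equation}
With integrals taken in $(\zeta,y)$, set
\[
E^2=\sum_{|I|=N}\int\Big(w\mu|\Psi_I|^2+\frac{\eps^2}\mu|\p^Ih|^2\Big),\qquad S_j^2=\sum_{|I|\le j}\|\p^I(U,h-\zeta)\|_{L^2}^2 .
\]
We write $|\p^NU|$, $|\p^Nh|$ and $|\Psi|$ for the Euclidean norms over all $|I|=N$. From \eqref{low}, \eqref{window} and \eqref{struct},
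\begin{equation}\label{equiv}
\int\mu|\p^NU|^2\le CE^2,\qquad S_N\le S_{N-1}+Cm^{-1/2}E,\qquad|\Pi_\xi\p^IU|\le|\Pi_\xi\Psi_I|+C\eps|\p^Ih| .
\end{equation}

\begin{lemma}\label{lem:top}
There is a constant $C_1$, independent of $N$, such that on $[t_1,T)$
\[
\frac d{dt}E^2\le C_1\frac\eps mE^2+C_Nm^{-1/2}E\,(E+S_{N-1}).
\]
\end{lemma}

\begin{proof}
We call a term \emph{lower order} if its $L^2$ norm is at most $C_NS_{N-1}$. In the Leibniz expansions below, at most one factor in each product has more than $k_0$ derivatives. By \eqref{low}, a product is therefore lower order unless one of its factors has at least $N$ derivatives.

\smallskip\noindent{\bf The commuted equation.}
Let $\mathcal L$ be the linearization of $\cE$ at $(U,h)$. Relabeling $\zeta$ gives, for any function $f$,
\[
\mathcal L(f\p_\zeta U,\,f\p_\zeta h)=\p_\zeta\big(f\,\cE(U,h)\big)=0 .
\]
With $f=\p^Ih/\mu$, this yields
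\[
\mathcal L(\p^IU,\p^Ih)=\mathcal L(\Psi_I,0)=\mu\cT\Psi_I+\M\p_\zeta\Psi_I+B\Psi_I,
\]
where $|B|\le C|\p U|\le C\eps$. The other terms of $\p^I\cE=0$ are those in which the derivatives are split among several factors. Separating the ones that contain a factor of order $N$, we obtain
\begin{equation}\label{comm}
\mu\cT\Psi_I+\M\p_\zeta\Psi_I+B\Psi_I=-\sum_iI_i\Big(\p_i\mu\;\cT\p^{I-e_i}U+\p_i\M\;\p_\zeta\p^{I-e_i}U\Big)+R_I,
\end{equation}
where $i$ runs over $t,\zeta,y_2,\dots,y_d$, and
\[
|R_I|\le C_N\big(\eps\mu|\p^NU|+\eps|\p^Nh|\big)+\text{lower order}.
\]

Multiply \eqref{comm} by $w\Psi_I$ and integrate. Integration by parts produces the derivatives $\p_t\mu$, $\p_{y_j}(\mu A(U,b_j))$ and $\p_\zeta\M$, which are bounded by $C\eps$. It also produces $-\frac12\int w'\,\Psi_I\cdot\M\Psi_I$, and $-\Psi_I\cdot\M\Psi_I$ is comparable to $|\Pi_\xi\Psi_I|^2$. Using \eqref{w} and summing over $I$, we see that the left side of \eqref{comm} contributes at least
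\begin{equation}\label{lhs}
\frac12\frac d{dt}\int w\mu|\Psi|^2+c\int|\Pi_\xi\Psi|^2-C\frac\eps mE^2-CE^2 .
\end{equation}

\smallskip\noindent{\bf The right side.}
By \eqref{equiv}, the terms $R_I$ contribute at most $C_N(E^2+m^{-1/2}ES_{N-1})$. By \eqref{glaeser}, the terms with $\p_i\mu$, $i\ne t$, contribute at most
\[
C_N\int\sqrt\mu\,|\Psi||\p^NU|\le C_Nm^{-1/2}E^2 .
\]

The remaining terms have coefficients of size $C_N\eps$. Estimated directly, they would make $C_1$ depend on $N$. However, neither kind couples the $r(\xi)$-components at top order. For the term with $\p_t\mu$, apply $\p^{I-e_t}$ to the first identity in \eqref{struct}:
\[
|r(\xi)\cdot\cT\p^{I-e_t}U|\le C_N\eps|\p^Nh|+\text{lower order}.
\]
For the terms with $\p_i\M$, differentiating $\M r(\xi)=0$ gives $r(\xi)\cdot(\p_i\M)r(\xi)=0$. Up to terms already estimated, both kinds therefore contribute at most
\[
C_N\eps\int\big(|\Pi_\xi\Psi||\p^NU|+|\Psi||\Pi_\xi\p^NU|\big)\le\frac c2\int|\Pi_\xi\Psi|^2+C_N\frac{\eps^2}mE^2+C_NE^2,
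\]
where we used \eqref{equiv}. The first term is absorbed by \eqref{lhs}, and $C_N\eps^2\le\eps$ for small $\eps$.

\smallskip\noindent{\bf The front.}
Applying $\p^I$ to \eqref{eik} gives
\[
(\p_t+\p_\xi\lambda\cdot\nabla_y)\p^Ih=\p_U\lambda\cdot\p^IU+R_I',\qquad|R'_I|\le C_N\eps|\p^Nh|+\text{lower order}.
\]
Multiply by $\eps^2\p^Ih/\mu$ and integrate. By \eqref{low}, and since $|\p^IU|\le|\Psi_I|+C\eps|\p^Ih|/\mu$,
\[
\frac d{dt}\int\frac{\eps^2}\mu|\p^Ih|^2\le C\int\frac\eps\mu\Big(\mu|\Psi_I|^2+\frac{\eps^2}\mu|\p^Ih|^2\Big)+C_N\big(E^2+m^{-1/2}ES_{N-1}\big).
\]
Summing over $I$ and adding the previous estimates proves the lemma.
\end{proof}

Time derivatives are included in $S_j$, so
\begin{equation}\label{descent}
S_{j-1}'\le C_NS_j,\qquad 1\le j\le N .
\end{equation}
By Lemma~\ref{lem:top}, \eqref{equiv} and \eqref{descent}, the quantity $F=E+S_{N-1}$ satisfies
\[
F'\le\Big(C_1\frac\eps m+C_Nm^{-1/2}\Big)F .
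\]
By \eqref{window},
\[
\int_{t_1}^t\frac\eps m\,dt'\le C\log\frac{m_1}{m(t)},\qquad\int_{t_1}^Tm^{-1/2}\,dt\le C\frac{m_1^{1/2}}\eps\le C\eps .
\]
By \eqref{init}, $F(t_1)\le C_Nm_1^{-1/2}$ and $S_N(t_1)\le C_N$. Gr\"onwall's inequality and \eqref{equiv} now give an integer $p\ge1$, \emph{independent of $N$}, such that
\[
S_N(t)\le C_N\,m_1^{-1}\Big(\frac{m_1}{m(t)}\Big)^{p+\frac12}.
\]
For $q>0$, $q\neq1$, \eqref{window} implies
\[
\int_{t_1}^t\Big(\frac{m_1}m\Big)^qdt'\le C_q\,\eps^3\Big(\frac{m_1}{m(t)}\Big)^{\max(q-1,0)} .
\]
Integrating \eqref{descent} $p+1$ times, we obtain
\[
S_{N-p-1}(t)\le C_N\big(1+\eps^{3(p+1)}m_1^{-1}\big)\le C_N .
\]

Now fix $N$ so large that $N-p-1\ge k_0+1+d$ and $k_0\ge4$. By Sobolev embedding, all derivatives of $(U,h-\zeta)$ of order at most $k_0+1$ are bounded by $C_N$ on $[t_1,T)$. The same is true of $(U^a,h^a-\zeta)$. Since $T-t_1\le C\eps^3$, \eqref{init} shows that \eqref{boot} holds with $C_N\eps^3$ in place of $\eps^2$. This closes the bootstrap.

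\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Blowup time and rate.}
Suppose that $m$ has a positive limit as $t\to T$. Then the physical gradient $\nabla_yU+\mu^{-1}\xi\,\p_\zeta U$ is bounded, so $U$ continues smoothly past $T$ \cite{Majda}, and so does $h$. We have $T<t_1+\eps^2$, and \eqref{boot} has been strictly improved. This contradicts the maximality of $T$. Hence $m(t)\to0$, and by \eqref{window} $m(t)$ is comparable to $\eps(T-t)$.

By \eqref{low}, and by \eqref{steep} at a minimum point of $\mu$, the norm $\|\nabla U(t)\|_{L^\infty}$ is comparable to $\eps/m(t)$. So $T=T_\eps$ is the lifespan, and \eqref{rate} holds on $[t_1,T_\eps)$. Moreover $T_\eps-t_1$ is comparable to $\eps^3=t_*-t_1$, so \eqref{tstar} gives $T_\eps=T_*/\eps+O(1)$.

On $[0,t_1]$, the quantities $T_\eps-t$ and $t_*-t$ are comparable. By Proposition~\ref{prop:long} it suffices to prove \eqref{rate} for $\widehat U$. The upper bounds follow from \eqref{app1} and \eqref{ma}. The lower bound follows from \eqref{steep} when $m^a\le c_0$. When $m^a>c_0$ it reads $\|\nabla\widehat U\|_{L^\infty}\ge c\eps$, and it holds because the $y$-average of $r\cdot V_0$ is the nonconstant function $2a(\zeta)$.

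\paragraph{Vorticity.}
Let $(\cT U)_u$ be the velocity component of $\cT U$. The velocity component of the equation is
\[
\mu(\cT U)_u+(1+\alpha\sigma)\big(\xi\,\p_\zeta\sigma-|\xi|\p_\zeta u\big)=0 .
\]
Taking the exterior product with $\xi$, we find
\begin{equation}\label{curl}
\curl u=\nabla_y\wedge u+\frac{\xi\wedge\p_\zeta u}\mu=\nabla_y\wedge u+\frac{\xi\wedge(\cT U)_u}{(1+\alpha\sigma)|\xi|}.
\end{equation}
This holds on $[t_1,T_\eps)$, and it holds for $(U^a,h^a)$ on $[0,t_1]$ up to $O(\eps^\infty)$. The last expression contains no $\zeta$-derivative. Insert \eqref{app1}, using \eqref{boot} for $t\ge t_1$. The term $\eps a(\zeta)r$ contributes $O(\eps^2)$. The term $\eps W\circ h_0$ contributes $\eps(\curl v)\circ h_0+O(\eps^2)$, by the same identity for the linear equations. Since $h=h_0+O(\eps)$, we obtain \eqref{vort}.

\paragraph{Profile and location.}
Assume (H3). We use $(U^a,h^a)$ for $t\le t_1$ and $(U,h)$ afterwards. Where $\mu$ is small, $\zeta$ is close to $\zeta_*$ and $\eps t$ is close to $T_*$. There $\p_\zeta^2\mu=\eps t\,\Gamma a'''+O(\eps)\ge c$. A nonnegative function whose second derivative is at least $c$ on an interval of length $l$ has integral at least $cl^3/24$ on it. Therefore
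\begin{equation}\label{cubic}
|h(t,\zeta_2,y)-h(t,\zeta_1,y)|\ge c|\zeta_2-\zeta_1|^3\qquad\text{for }|\zeta_2-\zeta_1|\le2\pi .
\end{equation}
Together with $|\p U|+|\nabla_yh|\le C\eps$, this gives $\|U(t)\|_{C^{1/3}}\le C\eps$ in physical coordinates.

The pair $(U,h)$ extends to $t=T_\eps$ in $C^{k_0}$, and \eqref{cubic} persists. So $U(t)$ converges uniformly to a limit that is $C^1$ wherever $\mu>0$. At time $T_\eps$ the function $\mu$ has a zero, and there $\p_\zeta\mu=0$ while $|\p_\zeta U|\ge c\eps$ by \eqref{steep}. Near this point, at fixed $y$, the increments satisfy
\[
|\Delta U|\ge c\eps|\Delta\zeta|\ge c\eps|\Delta\theta|^{1/3}.
\]
So the limit is not in $C^\beta$ for $\beta>1/3$. At any zero of $\mu$ we have $\mu_0(T_*,\zeta)=O(\eps)$, hence $|\zeta-\zeta_*|\le C\eps^{1/2}$. It follows that $h=h_0(T_*,\zeta_*)+O(\eps)$, which is \eqref{loc}.

\paragraph{Stability.}
The argument used Proposition~\ref{prop:long} only for finitely many derivatives and with a finite power of $\eps$. The proof of that proposition loses a fixed power of $\eps$ at each fixed order. It therefore gives the same bounds if the datum is changed by $\eps^{N_0}$ in $H^{N_0}$, with $N_0$ large. \qed

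\section{Concluding remarks}\label{sec:concl}

We have shown that on a typical torus the first Burgers equation to break in the averaged system produces a true shock of the Euler equations, at the predicted time and place. Two cases are not covered.

The first is that of resonant lattices, including the square one. There the rays of the main wave are closed. A shear flow can be constant along them while varying across them, so that $\delta=0$ for some $k'\neq0$ and Step~3 of Proposition~\ref{prop:formal} fails. We do not think that this is only a defect of the method. A formal computation suggests that such a shear adds a small dispersive term to the Burgers equation, much as a transversely periodic medium does in \cite{KQ}. This could delay the shock. For irrotational flows the stationary terms are of size $\eps^2$ rather than $\eps$, and we expect the theorem to survive.

\begin{conjecture}
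For irrotational data satisfying (H1), the lifespan satisfies $\eps T_\eps\to T_*$ on every flat torus.
\end{conjecture}

The second case is that of profiles for which several $T_\nu$ equal $T_*$. These form a nowhere dense set, but they include natural symmetric examples. Treating them would require unfolding several crossing waves at once.

\appendix
\section{Small divisors}\label{sec:app}

\begin{lemma}\label{lem:ae}
The condition of Definition~\ref{def:dio} holds for Lebesgue almost every positive definite matrix $g$.
\end{lemma}

\begin{proof}
Fix $D\ge1$ and a ball $B$ in the space of symmetric matrices. A nonzero integer polynomial $P$ of degree at most $D$ satisfies $\sup_B|P|\ge c$. By the Remez inequality, $\{g\in B:|P(g)|\le\eta\}$ has measure at most $C\eta^{1/D}$. The number of such $P$ with $\|P\|\le H$ is polynomial in $H$. Taking $\eta=\|P\|^{-s}$ with $s$ large, the Borel--Cantelli lemma shows that almost every $g\in B$ satisfies $|P(g)|>\|P\|^{-s}$ for all but finitely many $P$. Almost every $g$ is also a zero of none of them.
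\end{proof}

\begin{lemma}\label{lem:arith}
Let $\T$ be Diophantine.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\alph{enumi})}
\item If $k,\tilde k\in\Lambda^*$ and $|k|=|\tilde k|$, then $\tilde k=\pm k$.
\item If $n\in\Lambda^*$ is primitive, $k\in\Lambda^*$, $\omega\in\Omega_p$ and $\omega|n|=n\cdot k$, then $k\in\Z n$.
\item For each $p$ there are $c,s>0$ with the following property. Let $P$ be an integer polynomial of degree at most $p$, let $k_1,\dots,k_p\in\Lambda^*$, and let $H\ge1$ bound $\|P\|$ and all $|k_i|$. Then $z=P(g,|k_1|,\dots,|k_p|)$ is either zero or satisfies $|z|\ge cH^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries $g_{ij}$, $i\le j$, are algebraically independent, so an integer polynomial relation among them holds identically. Identify lattice vectors with their integer coordinates, so that $|k|^2=k^Tgk$ is a linear form in $g$.

(a) We get $k\otimes k=\tilde k\otimes\tilde k$, and hence $\tilde k=\pm k$.

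(b) Write $\omega=\sum c_\nu|\nu|$ with $c_\nu\in\Z$, where $\nu$ runs over primitive vectors modulo sign. The linear forms $|\nu|^2$ are pairwise nonproportional, so no nonempty product of distinct ones is a square in $\mathbb Q(g)$. Their square roots $|\nu|$ are therefore linearly independent over $\mathbb Q(g)$. Comparing coefficients in $\omega=\frac{n\cdot k}{|n|^2}|n|$ gives $n^Tg(k-c_nn)=0$. This holds identically in $g$, so $k=c_nn$.

(c) Consider the polynomial $\prod_\pm\big(X-P(g,\pm|k_1|,\dots,\pm|k_p|)\big)$, the product being over all choices of signs. Its coefficients are even in each $|k_i|$. They are thus integer polynomials in $g$, of bounded degree and with coefficients at most $CH^C$. Suppose $z\ne0$. The lowest coefficient that does not vanish is, up to sign, the product of the nonzero roots, and $z$ is one of these. This coefficient has modulus at least $cH^{-s}$ by Definition~\ref{def:dio}. Every root has modulus at most $CH^C$, and the claim follows with a larger $s$.
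\end{proof}

\end{document}
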